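# Explicit Fourier decay and sharp additive energy for Patterson–Sullivan measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove polynomial Fourier decay, with an explicit exponent, for the Patterson–Sullivan measure of every Zariski dense convex cocompact group of isometries of $\mathbb H^{d+1}$. If $\varepsilon$-neighbourhoods of spheres have measure $O(\varepsilon^\alpha)$, the exponent is at least $\alpha^2/(6(d+\alpha))$. For surfaces, $\alpha$ is the dimension $\delta$ of the limit set. This gives an explicit exponent for every $\delta\in(0,1)$ and improves the known one for every $\delta>1/2$. The main input is a bound for additive energies of all orders. For surfaces this bound is sharp, and it includes the estimate conjectured by Dyatlov.

## 1. Introduction

Let $\Gamma$ be a non-elementary convex cocompact group of isometries of $\mathbb H^{d+1}$, with limit set $\Lambda$, critical exponent $\delta$ and Patterson–Sullivan measure $\mu$. We exclude the cocompact case, where $\mu$ is smooth, and use upper half-space coordinates in which $\Lambda$ is a compact subset of $\mathbb R^d$. By Sullivan [Su],
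$$\mu(B(x,r))\asymp r^\delta\qquad(x\in\Lambda,\ 0<r\le1).\tag{1.1}$$

A *sphere* means a round $(d-1)$-sphere or an affine hyperplane, and $\Sigma^{(\varepsilon)}$ denotes the $\varepsilon$-neighbourhood of $\Sigma$. We call $\alpha>0$ a *non-concentration exponent* if
$$\mu(\Sigma^{(\varepsilon)})\le C\varepsilon^\alpha\qquad\text{for all spheres }\Sigma\text{ and all }\varepsilon>0.\tag{1.2}$$
Necessarily $\alpha\le\min(\delta,1)$. If $\delta>d-1$, then $\alpha=\delta-d+1$ works by (1.1). In particular, **$\alpha=\delta$ works when $d=1$**. Every Zariski dense $\Gamma$ has a non-concentration exponent (Proposition 8.1).

### Previous results

The problem is to bound $\int e^{i\lambda\varphi}\psi\,d\mu$ by $O(|\lambda|^{-\kappa})$ for non-stationary phases $\varphi$.

* Bourgain and Dyatlov [BD] did this for $d=1$, with a non-explicit $\kappa(\delta)>0$. The underlying sum-product estimate was quantified by Orponen, de Saxcé and Shmerkin [OSS], with an exponentially small exponent.
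* Li, Naud and Pan [LNP] treated Schottky groups for $d=2$. Khalil [K] treated all Zariski dense convex cocompact groups; see also Baker, Khalil and Sahlsten [BKS]. These exponents are not explicit.
* Lequen and Sahlsten [LS] obtained, for $d=1$, $\delta>1/2$ and linear phases, the explicit exponent
$$\kappa_{\rm LS}(\delta)=\frac{\delta(2\delta-1)}{(2\delta+1)(3-\delta)}.$$

I know of no earlier explicit exponent for $\delta\le 1/2$ or for $d\geq2$. Surfaces with cusps are treated in [LPS] and are not considered here.

### New results

Put
$$\kappa_d(\alpha)=\max_{k\ge1}\frac{\min(d,k\alpha)+\alpha-d}{6k}\ \ge\ \frac{\alpha}{6\lceil d/\alpha\rceil}\ >\ \frac{\alpha^2}{6(d+\alpha)}.$$

**Theorem A.** *Let $\alpha$ be a non-concentration exponent, let $0<\kappa<\kappa_d(\alpha)$, and let $A\ge1$. There is $C$ such that*
$$\Big|\int e^{i\lambda\varphi}\psi\,d\mu\Big|\le C|\lambda|^{-\kappa}\qquad(\lambda\ne0)$$
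*whenever $\varphi$ is real, $\|\varphi\|_{C^2}+\|\psi\|_{C^1}\le A$, and $|\nabla\varphi|\ge 1/A$ on $\Lambda\cap\operatorname{supp}\psi$.*

This makes the main theorem of [K] explicit in its full generality. The dependence on $\alpha$ is necessary. If $\kappa_*$ and $\alpha_*$ are the suprema of the admissible decay and non-concentration exponents, then Theorem A and Proposition 8.1 give
$$\frac{\alpha_*^2}{6(d+1)}\le\kappa_*\le\alpha_* .$$

For surfaces,
$$\kappa_1(\delta)\ge\max\Big(\frac{\delta}{6\lceil1/\delta\rceil},\ \frac{2\delta-1}{6}\Big).$$
So the Fourier dimension of $\Lambda$ is always at least $\delta^2/(3(1+\delta))$. Since $(2\delta+1)(3-\delta)-6\delta=(1-\delta)(3+2\delta)>0$, we also have $\kappa_1(\delta)>\kappa_{\rm LS}(\delta)$ for all $\delta\in(1/2,1)$.

| $\delta$ | $1/10$ | $1/4$ | $1/2$ | $3/5$ | $3/4$ |
|---|---|---|---|---|---|
| $\kappa_{\rm LS}(\delta)$ | none | none | none | $1/44$ | $1/15$ |
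| $\kappa_1(\delta)$ | $1/600$ | $1/96$ | $1/24$ | $1/20$ | $1/12$ |

The qualitative $L^2$-flattening theorem used in [K] is replaced by the following estimate.

**Theorem B.** *Let $\alpha$ be a non-concentration exponent, $k\ge1$, $A\geq 1$ and $\varepsilon>0$. Let $g:\mathbb R^d\to\mathbb R^d$ satisfy $\|Dg\|_{C^1}\le A$, and suppose $\|Dg(x)^{-1}\|\le A$ on a Borel set $\Lambda'\subset\Lambda$. Then for $0<r\le1$,*
$$\mu^{\otimes2k}\Big\{x\in(\Lambda')^{2k}:\Big|\sum_{i\le k}g(x_i)-\sum_{i>k}g(x_i)\Big|\le r\Big\}\le C\,r^{\min(d,k\alpha)-\varepsilon},$$
*where $C$ does not depend on $g$, $\Lambda'$ or $r$.*

For $d=1$ the exponent $\min(1,k\delta)$ is optimal. Indeed, for $g=\mathrm{id}$ and $\Lambda'=\Lambda$, the diagonal contributes $\gtrsim r^{k\delta}$, and Cauchy–Schwarz gives the lower bound $\gtrsim r$.

For $d=1$ and $k=2$, with $g$ a Möbius map cut off near its pole, Theorem B gives the bound $r^{\delta+\min(\delta,1-\delta)-\varepsilon}$ predicted in [D, Conjecture 5.7]. The earlier bounds [DZ, CT] improve the trivial exponent $\delta$ by a small amount that depends on the regularity constant. Results on the Hausdorff dimension or absolute continuity of convolutions, such as [HS, ARW], do not give these $L^2$ bounds.

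**Remark (resonances).** For surfaces, Soares [So] shows that decay with exponent $\kappa$ as in Theorem A leaves only finitely many resonances in $\operatorname{Re}s>\delta-\frac{\delta\kappa}{2\delta+2\kappa}+\varepsilon$. By Theorem A this covers the half-plane $\operatorname{Re}s>\delta-\frac{\delta}{12\lceil1/\delta\rceil+2}+\varepsilon$. At $\delta=1/2$ the gap is $1/52$; compare the gap $1/64$ of [CD].

### Method

We express the additive energy as the minimum of an entropy functional (§3) and study near-minimizers. Unless the sum gains a full dimension, a near-minimizer behaves as if it had exact overlaps (§§4–5). Distinct Möbius maps have distinct poles, and this forces each coordinate involved in an overlap to lose a definite amount of entropy (§6).

The strategy of §§4–5 is inspired by Hochman [H] and Shmerkin [Sh], with local entropy averages as in [HS] and linearization as in [BHR]. The inverse theorem we need is proved from scratch. The deduction of Theorem A (§7) follows the averaging strategy of [K] and uses the distribution of poles as in [BD].

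## 2. Charts

Multiplying $\mu$ by a smooth positive density does not affect any of the statements. So we assume $d\mu(\gamma z)=|\gamma'(z)|^\delta d\mu(z)$, where $|\gamma'|$ is the Euclidean conformal factor.

Write $\iota(w)=w/|w|^2$, so that $|\iota(w)-\iota(w')|=|w-w'|/(|w||w'|)$. Since $\infty\notin\Lambda$, the stabilizer of $\infty$ is finite and $\Gamma\infty\setminus\{\infty\}$ is bounded. Every $\gamma\in\Gamma$ outside this stabilizer has the form
$$\gamma(w)=\gamma(\infty)+s_\gamma O_\gamma\,\iota(w-y_\gamma),\qquad \gamma^{-1}(w)=y_\gamma+s_\gamma O_\gamma^{-1}\iota(w-\gamma(\infty)).\tag{2.1}$$
Here $s_\gamma>0$, $O_\gamma\in O(d)$, and the *pole* $y_\gamma=\gamma^{-1}\infty$ lies in a fixed bounded set.

Let $o=(0,1)\in\mathbb H^{d+1}$. For $x\in\Lambda$ and an integer $t\ge0$, a *$t$-chart at $x$* is an element $\gamma\in\Gamma$ with $\operatorname{dist}(\gamma o,(x,2^{-t}))\le C_0$. By convex cocompactness, charts exist if $C_0$ is large. We allow $C_0$ to be increased a bounded number of times. With this convention, a $t$-chart at $x$ is also one at each point of $\Lambda\cap B(x,O(2^{-t}))$.

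A dyadic cube of side $2^{-t}$ is said to have *level* $t$. Fix $t$-charts $\gamma_t(x)$ that depend only on the level-$t$ cube containing $x$. Conversely, $\gamma_t(x)$ determines this cube up to $O(1)$ choices.

**Lemma 2.1.** *Let $\gamma$ be a $t$-chart at $x$, and let $z=\gamma^{-1}x$.*

(a) *On a ball $B(z,c)$ we have $|\gamma'|\asymp2^{-t}$, and the derivatives of $\gamma$ of each positive order are $O(2^{-t})$. In particular $y_\gamma\notin B(z,c)$. On $\Lambda\cap B(x,O(2^{-t}))$, the map $\gamma^{-1}$ multiplies distances by $\asymp2^t$ and measure by $\asymp2^{\delta t}$.*

(b) *For large $t$ we have $s_\gamma\asymp2^{-t}$. If $|y-x|\gtrsim1$, with $y=\infty$ allowed, then $|\gamma^{-1}y-y_\gamma|\lesssim2^{-t}$. If $y,y'$ are two such points in a fixed bounded set, then $|\gamma^{-1}y-\gamma^{-1}y'|\asymp2^{-t}|y-y'|$.*

(c) *For large $t$ and $r\ge2^{-t}$, at most $O((2^tr)^\delta)$ of all the $t$-charts have their pole in a given ball of radius $r$.*

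(d) *The element $\gamma^{-1}\gamma_{t+n}(x)$ is an $n$-chart at $z$. For large $n$, as $x$ ranges over one level-$t$ cube, only $O(1)$ of the elements $\gamma_{t+n}(x)$ have their pole in a given ball of radius $2^{-n}$.*

(e) *Assume (1.2). If $b\ge t$, $\rho\ge2^{-b}$ and $\Sigma$ is a hyperplane, then $\Lambda\cap B(x,O(2^{-t}))\cap\Sigma^{(\rho)}$ meets $O(2^{\delta(b-t)}(2^t\rho)^\alpha)$ cubes of level $b$.*

*Proof.* We have $\gamma(w)=x+2^{-t}h(w)$, where $h$ lies in a fixed compact set of Möbius maps and $h(z)=0$. Such maps are uniformly bi-Lipschitz in the chordal metric, and $\Lambda$ is bounded. This gives (a).

For large $t$, $\gamma$ does not fix $\infty$. Then (a) and (2.1) give $s_\gamma\asymp2^{-t}$ and $|\gamma(\infty)-x|\lesssim2^{-t}$. Now (b) follows from the formula for $\gamma^{-1}$.

Applying (b) to a point of $\Lambda$ far from $x$ shows that $y_\gamma$ is within $O(2^{-t})$ of $\Lambda$. By (2.1), $\gamma^{-1}o$ is at bounded distance from $(y_\gamma,2^{-t})$. Discreteness and (1.1) give (c).

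The map $h^{-1}$ sends $(0,2^{-n})$ to within bounded distance of $(z,2^{-n})$. Hence $B=\gamma^{-1}\gamma_{t+n}(x)$ is an $n$-chart at $z$. The pole of $\gamma B$ is $B^{-1}y_\gamma=y_B+O(2^{-n})$, by (a) and (b). So (d) follows from (c).

For (e) we may assume that $2^t\rho$ is small. Then $\gamma^{-1}$ maps $\Lambda\cap B(x,O(2^{-t}))\cap\Sigma^{(2\rho)}$ into the $O(2^t\rho)$-neighbourhood of the sphere $\gamma^{-1}\Sigma$. This set therefore has measure $O(2^{-\delta t}(2^t\rho)^\alpha)$, and (1.1) gives the count. ∎

## 3. An entropy inequality

Logarithms are to base 2. We write $H$ for Shannon entropy and $I$ for mutual information. For a random vector $V$, we write $V_t$ for the level-$t$ cube containing $V$.

One variable *essentially determines* another if each value of the first is compatible with $O(1)$ values of the second. The corresponding conditional entropy is then $O(1)$. We also use Fano's inequality in the following form: if, given $V'$, the variable $V$ has at most $2^n$ possible values, and only $O(1)$ possible values outside an event $E$, then $H(V|V')\le O(1)+n\,\mathbb P(E)$.

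Fix $k$ and a non-concentration exponent $\alpha$. Let $0\le j\le d$. Consider any random variable $X=(X^1,\dots,X^k)\in\Lambda^k$, whose coordinates need not be independent, and any linear map $\pi:\mathbb R^d\to\mathbb R^j$ with orthonormal rows. Put
$$Y=\pi(X^1+\dots+X^k).$$
For integers $0\le a\le b$ define the *cost*
$$F(a,b)=H(Y_b|Y_a)+2\big(k\delta(b-a)-H(X_b|X_a)\big).$$
It is additive, $F(a,c)=F(a,b)+F(b,c)$, and $|F(a,b)|\lesssim b-a$. Set
$$\Phi_j(N)=\inf_{X,\pi,s}F(s,s+N).$$
This sequence is superadditive, so
$$\tau_j:=\lim_{N\to\infty}\Phi_j(N)/N=\sup_N\Phi_j(N)/N$$
exists.

We write $F(a,b|\mathcal C)$ when both entropies are further conditioned on $\mathcal C$. Conditional laws of $X$ are admissible in the infimum, so
$$F(a,b|\mathcal C)\ge\Phi_j(b-a).\tag{3.1}$$

**Theorem C.** *For $0\le j\le d$ we have $\tau_j\ge\min(j,k\alpha)$.*

*Proof of Theorem B from Theorem C.* For a finite positive measure $\varrho$ on $\mathbb R^d$ and $R=2^N$, we have the standard equivalences
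$$\sum_{J\text{ of level }N}\varrho(J)^2\ \asymp\ \varrho^{\otimes2}\{|x-y|\le 1/R\}\ \asymp\ R^{-d}\sup_{\xi_0}\int_{|\xi-\xi_0|\le R}|\hat\varrho|^2\,d\xi.\tag{3.2}$$
We must bound these quantities by $2^{-\tau_dN+o(N)}$ for $\varrho=(g_*(\mu|_{\Lambda'}))^{*k}$. It suffices to treat $N=m^2$. By the triangle inequality in $L^{2k}$ on the Fourier side, we may assume that $\Lambda'$ lies in one level-$m$ cube. This loses a factor $2^{O(m)}$.

Let $\mathcal E=\sum_J\varrho(J)^2$, which we may assume is positive. Let $J(x)$ be the level-$N$ cube containing $\sum_i g(x^i)$. Let $X$ have density $\varrho(J(x))/\mathcal E$ with respect to $(\mu|_{\Lambda'})^{\otimes k}$. Put $V=\sum_i g(X^i)$ and $\ell=\mathbb E\log\varrho(J(X))$. Then
$$H(V_N)=\log\mathcal E-2\ell,\qquad \ell-\log\mathcal E\ge k\delta N-H(X_N)-O(1),$$
where the second relation follows from the log-sum inequality and (1.1). Hence
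$$-\log\mathcal E\ge H(V_N)+2(k\delta N-H(X_N))-O(1).$$

Take $\pi=\mathrm{id}$ and fix $x_0\in\Lambda'$. For $u\ge m$, the variable $X_u$ essentially determines $V_u$. Given $X_u$, we have $V=\text{const}+Dg(x_0)Y+O(2^{-u-m})$. Since $X_m$ is constant, the chain rule and (3.1) give
$$-\log\mathcal E\ge\sum_{u=m,2m,\dots,N-m}F(u,u+m|X_u)-O(m)\ge(m-1)\Phi_d(m)-O(m).$$
The right side is $\tau_dN-o(N)$, uniformly in $g$ and $\Lambda'$. ∎

We prove Theorem C by induction on $j$. By (1.1), $H(X_b|X_a)\le k\delta(b-a)+O(1)$, so $\tau_0\ge0$. If $\tau_j\ge1+\tau_{j-1}$, the inductive step is immediate. So in §§4–6 we fix $j\ge1$, write $\tau=\tau_j$ and $\Phi=\Phi_j$, and **assume**
$$\beta:=1+\tau_{j-1}-\tau>0.\tag{3.3}$$
We will show that $\tau\ge k\alpha$.

## 4. An inverse theorem

The next lemma says that, when the cost is nearly minimal, a random translation $T$ that is nearly independent of both $Y$ and $Y-T$ has little entropy.

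**Lemma 4.1.** *For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Take any $X,\pi,u,m$, and any finitely valued random vector $T\in\mathbb R^j$ on the same probability space. Put $U=Y-T$ and*
$$\mathcal I=I(T;Y_{u+m})+I(T;U_{u+m}),\qquad e=F(u,u+m)-\Phi(m).$$
*Then*
$$H(T_{u+m}|T_u)\le\varepsilon m+C_\varepsilon(1+\mathcal I+e).$$

*Proof.* We will choose a large integer $K$ and then a much larger integer $M$. Implicit constants do not depend on them. We may assume $m>5M$. The index $v$ ranges over $u+3M\le v\le u+m-2M$, and we write $a=v-3M$ and $b=v+2M$. In this proof, distances in $\mathbb R^j$ are in the sup norm, and $\|\cdot\|$ is total variation distance.

*Step 1: smoothing.* Let $\epsilon_1,\epsilon_2,\dots$ be uniform in $\{\pm1\}^j$, independent of each other and of $(X,T)$. Put
$$\omega^{(t)}=\sum_{i>t}2^{-i-1}\epsilon_i,\qquad Y^{(t)}=Y+\omega^{(t)},\qquad U^{(t)}=U+\omega^{(t)}.$$
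The vector $\omega^{(t)}$ is uniform on the centred cube of side $2^{-t}$. Given $Y_t$, the variable $Y^{(t)}$ lies in a cube of twice that side. Comparing differential entropies gives $I(T;Y^{(t)})\le I(T;Y_t)+j$.

Let $D=\omega^{(a)}-\omega^{(b)}$. It is independent of $(T,Y^{(b)})$, and $Y^{(a)}=Y^{(b)}+D$. Therefore
$$I(T;D|Y^{(a)})=I(T;Y^{(b)})-I(T;Y^{(a)}).$$
For the same reason, $I(T;Y^{(t)})$ is non-decreasing in $t$. All of this also holds for $U$. Thus the numbers $i_v=I(T;D|Y^{(a)})+I(T;D|U^{(a)})$ satisfy
$$\sum_v i_v\le5M(\mathcal I+2j).\tag{4.1}$$

*Step 2: approximate translation invariance.* Let $P(y)$ be the law of $D$ given $Y^{(a)}=y$, and $P'(y)$ its law given $U^{(a)}=y$. The pairs $(T,Y^{(a)})$ and $(T,U^{(a)})$ carry the same information. So Pinsker's inequality gives
$$\mathbb E\|P(Y^{(a)})-P'(U^{(a)})\|\lesssim\sqrt{i_v}.$$
Let $T'$ be a conditionally independent copy of $T$ given $(U^{(a)},T_v)$, and put $\Delta=T'-T$. Then $|\Delta|\le2^{-v}$, and $(U^{(a)},Y^{(a)}+\Delta)$ has the same law as $(U^{(a)},Y^{(a)})$. Hence
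$$\mathbb E\|P(Y^{(a)})-P(Y^{(a)}+\Delta)\|\lesssim\sqrt{i_v}.$$

Let $q_y$ be the law of $Y$ given $Y^{(a)}=y$. It is the normalized restriction of the law of $Y$ to the cube of side $2^{-a}$ centred at $y$. Let $\sigma(y)$ be the $q_y$-mass within $2^{-v}$ of the boundary of this cube. Since $\omega^{(a)}$ is uniform, $\mathbb E\sigma(Y^{(a)})\lesssim2^{-3M}$. Restricting to the intersection of the two cubes shows that
$$\|q_y-q_{y+\Delta}\|\le\sigma(y)+\sigma(y+\Delta).$$
Also $|Y^{(a)}-Y-D|\le2^{-b-1}$. So a coupling of $P(y)$ with $P(y+\Delta)$ gives a coupling of $q_y$ with $q_{y+\Delta}$ in which, whenever the two values of $D$ agree, the two points differ by $\Delta$ up to an error $2^{-b}$.

Combine these two couplings and apply Markov's inequality. Outside an event of probability $O(2^{2M}\sqrt{i_v}+2^{-M})$, the pair $(y,\Delta)=(Y^{(a)},\Delta)$ has the following property:

> $(*)$ There are random vectors $W,W'$, each with law $q_y$, such that $|W'-W-\Delta|\le2^{-b}$ with probability at least $1-2^{-2M}$.

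*Step 3: invariance is expensive.* Let $f_v(y)$ be the cost $F(v-M,v)$ for the law of $X$ given $Y^{(a)}=y$. We always have $f_v(y)\ge\Phi(M)$. We claim that
$$(*)\ \text{ and }\ |\Delta|\ge2^{-v-K}\quad\Longrightarrow\quad f_v(y)\ge\Phi(M)+\beta M/2.\tag{4.2}$$

Fix such $y$ and $\Delta$. Let $l$ be uniform in $\{0,\dots,2^M-1\}$ and independent of $W$. Iterating the coupling in $(*)$, we find that with probability at least $1-2^{-M}$, the vector $W+l\Delta$ is within $2^{-v}$ of a vector with law $q_y$. Only $2^{O(M)}$ level-$v$ cubes are involved, so Fano's inequality gives
$$H((W+l\Delta)_v)\le H(W_v)+O(1).$$

Let $\pi':\mathbb R^j\to\mathbb R^{j-1}$ have orthonormal rows and kernel $\mathbb R\Delta$. The cube $(W+l\Delta)_v$ essentially determines the pair $(W_{v-M},(\pi'W)_v)$, which is a function of $W$. Moreover $H((W+l\Delta)_v|W)\ge M-K-O(1)$. Therefore
$$H(W_v|W_{v-M})\ge H((\pi'W)_v|W_{v-M})+M-K-O(1).$$
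Now apply (3.1) to the conditional law of $X$, with the map $\pi'\pi$ and with $\mathcal C=Y_{v-M}$. Since $X_{v-M}$ essentially determines $Y_{v-M}$, we obtain
$$f_v(y)\ge\Phi_{j-1}(M)+M-K-O(1).$$
By (3.3), this proves (4.2) once $M$ is large in terms of $K$.

*Step 4: summation.* Let $p_v$ be the probability that $f_v(Y^{(a)})\ge\Phi(M)+\beta M/2$. Given $X_{v-M}$, the variable $Y^{(a)}$ lies in a set of diameter $O(2^{-a})$. As in Step 1, it follows that $I(X_v;Y^{(a)}|X_{v-M})=O(1)$. Hence
$$\Phi(M)+p_v\beta M/2\le\mathbb Ef_v(Y^{(a)})\le F(v-M,v)+O(1).$$
By additivity, $\sum_vF(v-M,v)\le M(\tau m+e)+O(M^2)$. Therefore
$$\sum_vp_v\lesssim e+M+\Big(\tau-\frac{\Phi(M)}M+\frac1M\Big)m.\tag{4.3}$$

The variable $U^{(a)}$ is obtained from $U^{(u+m)}$ by adding independent noise. Using this, then Fano's inequality, and then Steps 2 and 3, we get
$$\begin{aligned}H(T_{v+K}|T_v,U^{(u+m)})&\le H(T_{v+K}|T_v,U^{(a)})=H(T_{v+K}|T_v,U^{(a)},T')\\&\lesssim1+K\,\mathbb P(|\Delta|\ge2^{-v-K})\\&\lesssim1+K\big(p_v+2^{-M}+2^{5M}i_v\big).\end{aligned}$$
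The sum over $v$ of the left side is at least $K\big(H(T_{u+m}|T_u)-\mathcal I-O(M)\big)$. With (4.1) and (4.3), this yields
$$H(T_{u+m}|T_u)\lesssim\Big(\frac1K+\frac1M+\tau-\frac{\Phi(M)}M\Big)m+M2^{5M}(1+\mathcal I+e).$$
Choose $K$ large and then $M$ large. ∎

## 5. Minimizing sequences

A *minimizing sequence* is a sequence of data $(X,\pi,s,N)$ with $N\to\infty$ and $F(s,s+N)=\tau N+o(N)$. We suppress the index of the sequence. By additivity and the lower bound $\Phi$,
$$F(a,b)=\tau(b-a)+o(N)\qquad\text{uniformly for }s\le a\le b\le s+N.\tag{5.1}$$
Elements of $\Gamma^k$ act on $\Lambda^k$ coordinatewise.

**Lemma 5.1.** *Take a minimizing sequence, and integers $t\in[s,s+N]$ with $t\to\infty$. Put $G=(\gamma_t(X^i))_{i\le k}$ and $Z=G^{-1}X$. Then*
$$I(X_t;Z_{s+N-t})=o(N),\tag{5.2}$$
$$H(Y_{s+N}\,|\,Y_t,Z_{s+N-t})=o(N).\tag{5.3}$$

*Proof.* Let $m=\lfloor\sqrt N\rfloor$. Let $\Theta$ be the level-$m$ cube containing the bounded vector $(2^ts_{G^i},O_{G^i},y_{G^i})_{i\le k}$. It is a function of $X_t$, and $H(\Theta)=O(m)$.

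For each value of $\Theta$, select one value $\hat G$ of $G$ that produces it. Put
$$\hat X=\hat GZ\in\Lambda^k,\qquad \hat Y=\pi\textstyle\sum_i\hat X^i.$$
By (2.1), $DG^i-D\hat G^i=O(2^{-t-m})$ on a ball of fixed radius about $Z^i$.

Let $u$ range over $t+m,t+2m,\dots$, with $u+m\le s+N$. Put $\mathcal B_u=(\Theta,Z_{u-t})$. Let $z$ be the centre of the cube $Z_{u-t}$, and define
$$T=\pi\textstyle\sum_i(G^iz^i-\hat G^iz^i).$$
This is a function of $(X_t,\mathcal B_u)$, and
$$Y=\hat Y+T+O(2^{-u-m}).\tag{5.4}$$
By Lemma 2.1(a) and (2.1), we have two further facts:

* The variables $X_u$ and $(X_t,\mathcal B_u)$ essentially determine each other.
* Given $\mathcal B_u$, the vector $\hat X$ lies in a set of diameter $O(2^{-u})$, and $\hat X_{u+m}$ and $Z_{u+m-t}$ essentially determine each other.

Applying (3.1) to $\hat X$ therefore gives
$$\Phi(m)\le H(\hat Y_{u+m}|\mathcal B_u)+2\big(k\delta m-H(Z_{u+m-t}|\mathcal B_u)\big)+O(1).$$
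On the other hand, (5.4) gives
$$F(u,u+m|X_u)=H(\hat Y_{u+m}|\mathcal B_u,X_t)+2\big(k\delta m-H(Z_{u+m-t}|\mathcal B_u,X_t)\big)+O(1).$$

Put $I_u=I(X_t;Z_{u+m-t}|\mathcal B_u)$. Conditioning on $X_t$ lowers the entropy of $Z_{u+m-t}$ by exactly $I_u$, and that of $\hat Y_{u+m}$ by at most $I_u+O(1)$. Because of the factor 2,
$$F(u,u+m|X_u)\ge\Phi(m)+I_u-O(1).$$
Also $F(u,u+m)-F(u,u+m|X_u)=J_u$, where $J_u=I(X_u;Y_{u+m}|Y_u)$. Writing $e_u=F(u,u+m)-\Phi(m)$, we conclude that
$$I_u+J_u\le e_u+O(1),\qquad\sum_u(1+e_u)=o(N).\tag{5.5}$$
The second statement follows from (5.1) and $\Phi(m)/m\to\tau$.

By the chain rule, $I(X_t;Z_{s+N-t})\le\sum_uI_u+O(m)$. This proves (5.2).

For (5.3), put $\mathcal C_u=(\mathcal B_u,Y_u)$. The two facts above and (5.4) give
$$I(T;(Y-T)_{u+m}|\mathcal C_u)\le I_u+O(1),\qquad I(T;Y_{u+m}|\mathcal C_u)\le J_u+O(1),$$
$$F(u,u+m|\mathcal C_u)\le F(u,u+m)+O(1),\qquad H(T_u|\mathcal C_u)=O(1).$$
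Here we used that $(X_t,\mathcal B_u)$ essentially determines $Y_u$, and that $X_u$ essentially determines $(T,\mathcal C_u)$.

Apply Lemma 4.1 conditionally on each value of $\mathcal C_u$, and average. This gives
$$H(T_{u+m}|\mathcal C_u)\le\varepsilon m+O_\varepsilon(1+e_u).$$
By (5.4), the triple $(T_{u+m},\Theta,Z_{u+m-t})$ essentially determines $Y_{u+m}$. So the same bound holds for $H(Y_{u+m}|Y_u,\Theta,Z_{s+N-t})$. Summing over $u$ and using (5.5) bounds the left side of (5.3) by $\varepsilon N+o(N)$. Since $\varepsilon$ is arbitrary, (5.3) follows. ∎

Next we choose a minimizing sequence whose entropy rates do not depend on the range of scales, or on conditioning by an event. For $S\subset\{1,\dots,k\}$ write $X^S=(X^i)_{i\in S}$. A subscript $E$ on $H$ or $I$ means that the quantity is computed under $\mathbb P(\cdot|E)$.

**Lemma 5.2.** *There are a minimizing sequence and numbers $\eta_S$ with the following property, along every subsequence. Suppose $s\le a<b\le s+N$ with $(b-a)/N$ bounded below. Suppose $E$ are events, possibly on extended probability spaces, with $\mathbb P(E)$ bounded below. Then for all $S$,*
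$$H_E(X^S_b|X_a)=\eta_S(b-a)+o(N).$$

*Proof.* Let $\mathcal K$ be the set of limits of the vectors $\big(H(X^S_{s+N}|X_s)/N\big)_S$ along minimizing sequences. It is nonempty and bounded, and it is closed by a diagonal argument. Order the subsets $S$ in any way, and let $\eta$ be the lexicographically smallest element of $\mathcal K$. Choose a minimizing sequence with limit $\eta$.

Split $[s,s+N]$ at $a$ and $b$, and split the probability space into $E$ and its complement. Give each of the six resulting pieces the weight (probability)$\times$(length)$/N$. Pass to a subsequence along which all weights and normalized entropies converge.

Conditioning on $1_E$ changes the cost by $O(1)$, and each piece costs at least $\Phi(\text{length})$. So each piece of positive limiting weight is itself a minimizing sequence, and its limit vector lies in $\mathcal K$.

By the chain rule, and since conditioning reduces entropy, $\eta$ is coordinatewise at least the weighted average of these vectors. Lexicographic minimality forces each of them to equal $\eta$. This applies in particular to the piece $([a,b],E)$. ∎

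## 6. Proof of Theorem C

Fix the sequence given by Lemma 5.2. Put
$$\eta_i^-=\eta_{\{1,\dots,i\}}-\eta_{\{1,\dots,i-1\}},\qquad \eta_i^+=\eta_{\{i,\dots,k\}}-\eta_{\{i+1,\dots,k\}}.$$
For $a,b,E$ as in that lemma,
$$\begin{aligned}H_E(X^i_b|X_a,X^{<i}_b)&=\eta^-_i(b-a)+o(N),\\ H_E(X^i_b|X_a,X^{>i}_b)&=\eta^+_i(b-a)+o(N).\end{aligned}\tag{6.1}$$
We have $0\le\eta_i^\pm\le\delta$ and $\sum_i\eta_i^-=\sum_i\eta_i^+=\eta_{\{1,\dots,k\}}$.

Call the index $i$ *free* if $\eta_i^->\delta-\alpha$ and $\eta_i^+>0$.

Fix a small $\theta>0$. Implicit constants in $O(\cdot)$ below do not depend on $\theta$. Set
$$n=\lfloor\theta^{10}N\rfloor,\quad n'=\lfloor\theta^9N\rfloor,\quad t=s+n,\quad t'=t+n',\quad L_r=\lfloor\theta^rN/2\rfloor\quad(0\le r\le8).$$

**Lemma 6.1.** *If $\theta$ is small enough and $i$ is free, then $H(X^i_t|X_s,Y_t)=o(N)$.*

*Proof.* Suppose that this entropy is at least $cN$ along a subsequence, for some $c>0$. Define $G,B\in\Gamma^k$ and $Z,W\in\Lambda^k$ by
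$$G^l=\gamma_t(X^l),\qquad G^lB^l=\gamma_{t'}(X^l),\qquad X=GZ=GBW.$$
By Lemma 2.1(d), $B^l$ is an $n'$-chart at $Z^l$.

*Step 1: resampling $G$.* Put $\mathcal D=(X_s,Y_{s+N},Z_{N-n})$. By Lemma 5.1,
$$I(X_t;\mathcal D|X_s,Y_t)\le I(X_t;Z_{N-n})+H(Y_{s+N}|Y_t,Z_{N-n})+O(1)=o(N).$$
Hence $H(G^i|\mathcal D)\ge cN-o(N)$.

Let $\bar X=\bar G\bar Z$ be a conditionally independent copy of $X$ given $\mathcal D$. Given $X_s$, there are $2^{O(n)}$ possible values of $G^i$. By Lemma 2.1(d) and Fano's inequality, the event
$$E_1=\{|y_{G^i}-y_{\bar G^i}|\ge2^{-n}\}$$
has probability bounded below.

We have $|Z-\bar Z|\lesssim2^{n-N}$ and $|Y-\bar Y|\lesssim2^{-s-N}$. Let $\mathbf e$ be the first row of $\pi$. Then
$$\sum_{l=1}^k\langle\mathbf e,\ G^lB^lW^l-\bar G^lB^lW^l\rangle=O(2^{-s-N}).\tag{6.2}$$
The poles of $G^l$ and $\bar G^l$ are at distance $\gtrsim1$ from $Z^l$. So both $G^lB^l$ and $\bar G^lB^l$ have conformal factor $\asymp2^{-t'}$ on a ball of fixed radius about $W^l$.

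*Step 2: resampling $B$.* Put $\mathcal D'=(X_s,G,\bar G,B^{>i},W_{N-n-n'})$. Since $\mathbb P(E_1)$ is bounded below, (5.2) at level $t'$ gives
$$I_{E_1}(X_{t'};W_{N-n-n'})=o(N).$$
Given $X_s$, the pair $(G,\bar G)$ has $2^{O(n)}$ possible values. Given $G$, the variables $B^l$ and $X^l_{t'}$ essentially determine each other. So (6.1) yields
$$H_{E_1}(B^i|\mathcal D')\ge H_{E_1}(X^i_{t'}|X_s,X^{>i}_{t'})-O(n)-o(N)\ge(\eta_i^+-O(\theta))n'-o(N).$$
Since $\eta_i^+>0$, this is at least a positive multiple of $n'$ when $\theta$ is small.

Take a conditionally independent copy of $(X,\bar X)$ given $\mathcal D'$. Denote its variables $B,W$ by $\tilde B,\tilde W$. Let $C_1$ be a large constant. By Lemma 2.1(c) and Fano's inequality, the event
$$E_2=E_1\cap\{|y_{B^i}-y_{\tilde B^i}|\ge C_12^{-n'}\}$$
has probability bounded below.

The copy also satisfies (6.2), with the same $G$ and $\bar G$. In that relation we may replace $\tilde W$ by $W$, because $|W-\tilde W|\lesssim2^{n+n'-N}$. Subtract it from (6.2). The terms with $l>i$ cancel, since $B^l=\tilde B^l$ for those $l$. We obtain
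$$\sum_{l\le i}\Psi_l(W^l)=O(2^{-L_0}),\tag{6.3}$$
where
$$\Psi_l(w)=2^{t'}\langle\mathbf e,\ G^lB^lw-\bar G^lB^lw-G^l\tilde B^lw+\bar G^l\tilde B^lw\rangle .$$
The derivatives of $\Psi_l$ of each positive order are $O(1)$ on a ball of fixed radius about $W^l$.

*Step 3: the relation is non-degenerate on $E_2$.* By (2.1),
$$\Psi_i(w)=\text{const}+\sum_{p=1}^4\frac{\langle v_p,w-y_p\rangle}{|w-y_p|^2},\qquad|v_p|\asymp1 .$$
The poles $y_p$ are the images of $y_{G^i}$ and $y_{\bar G^i}$ under $(B^i)^{-1}$ and $(\tilde B^i)^{-1}$. If $C_1$ is large, Lemma 2.1(b) shows that on $E_2$ they are pairwise $\gtrsim2^{-n-n'}$ apart.

Consider the polynomial
$$Q(w)=(\Psi_i(w)-\Psi_i(W^i))\prod_{p=1}^4|w-y_p|^2.$$
It has degree at most 8, and
$$|\nabla Q(y_1)|=|v_1|\prod_{p>1}|y_1-y_p|^2\gtrsim2^{-6(n+n')}.$$
Its Taylor coefficients at $W^i$ are bounded by a constant times the largest partial derivative of $\Psi_i$ at $W^i$ of order between 1 and 8. For small $\theta$ and large $N$, one of these partial derivatives therefore exceeds $2^{-L_8}$ in absolute value.

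Let $r\in\{0,\dots,7\}$ be least such that some partial derivative of order $r+1$ exceeds $2^{-L_{r+1}}$ in absolute value at $W^i$. Then there is a partial derivative $\partial$ of order $r$ such that
$$|\nabla\partial\Psi_i(W^i)|>2^{-L_{r+1}},\qquad\text{and}\qquad|\partial\Psi_i(W^i)|\le2^{-L_r}\ \text{ if }r\ge1.\tag{6.4}$$
After passing to a subsequence, we may fix $r$ and $\partial$ so that (6.4) holds on an event $E\subset E_2$ with probability bounded below.

*Step 4: loss of entropy.* Put $a=t'+\lceil L_r/2\rceil$ and $b=t'+L_r$. Work on $E$, and fix the values of $(X_a,X_b^{<i},\bar G,\tilde B)$. These data determine:

* the functions $\Psi_l$;
* the point $W^i$, up to $O(2^{-L_r/2})$;
* the points $W^l$ for $l<i$, up to $O(2^{-L_r})$.

They therefore determine $\partial\Psi_i(W^i)$ up to $O(2^{-L_r})$. This follows from (6.3) if $r=0$, and from (6.4) if $r\ge1$.

Fix one possible value $w_0$ of $W^i$. By Taylor's formula, every other possible value $w$ satisfies
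$$|\langle\nabla\partial\Psi_i(w_0),w-w_0\rangle|\lesssim2^{-L_r}.$$
So $w$ lies within $O(2^{L_{r+1}-L_r})$ of a fixed hyperplane. By Lemma 2.1(e), there are $O(2^{(\delta-\alpha)L_r/2+\alpha L_{r+1}})$ possible values of $W^i_{L_r}$, and hence of $X^i_b$.

Given $X_a$, the pair $(\bar G,\tilde B)$ has $2^{O(n')}$ possible values. Thus
$$H_E(X^i_b|X_a,X_b^{<i})\le(\delta-\alpha)L_r/2+\alpha L_{r+1}+O(n').$$
By (6.1), $\eta_i^-\le\delta-\alpha+O(\theta)$. For small $\theta$, this contradicts the assumption that $i$ is free. ∎

*End of the proof of Theorem C.* Let $S$ be the set of free indices. By Lemma 6.1, the chain rule and (6.1),
$$H(Y_t|Y_s)\ge H(Y_t|X_s)-O(1)\ge H(X_t^S|X_s)-o(N)\ge n\sum_{i\in S}\eta_i^--o(N).$$
Also
$$2H(X_t|X_s)=n\sum_i(\eta_i^-+\eta_i^+)+o(N).$$
Insert these into $F(s,t)=\tau n+o(N)$, divide by $n$, and let $N\to\infty$. We get
$$\tau\ge\sum_{i\in S}(2\delta-\eta_i^+)+\sum_{i\notin S}\big((\delta-\eta_i^-)+(\delta-\eta_i^+)\big).$$
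Each term in the first sum is at least $\delta\ge\alpha$. Each term in the second sum is at least $\alpha$, because either $\eta_i^-\le\delta-\alpha$ or $\eta_i^+=0$. Hence $\tau\ge k\alpha$. This completes the induction and proves Theorems C and B. ∎

## 7. Proof of Theorem A

Let $k$ attain the maximum in the definition of $\kappa_d(\alpha)$, and put $\sigma=\min(d,k\alpha)$. We may assume that $|\lambda|$ is large. Choose $R=2^t$ with $R^3\le|\lambda|<8R^3$.

*Step 1: decomposition.* Let $\{x_p\}$ be a maximal $R^{-1}$-separated subset of $\Lambda$. It has $O(R^\delta)$ points. Take a partition of unity $\{\chi_p\}$ on $\Lambda$, with $\chi_p$ supported in $B(x_p,2/R)$ and $O(R)$-Lipschitz. Discard those $p$ for which $\chi_p\psi$ vanishes on $\Lambda$. For the remaining ones, $|\nabla\varphi(x_p)|\asymp1$.

Write $\gamma_p$ for the chart $\gamma_t(x_p)$, and $y_p$ for its pole. Each chart occurs for $O(1)$ values of $p$. By conformality,
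$$\mathcal J:=\int e^{i\lambda\varphi}\psi\,d\mu=R^{-\delta}\sum_p\int e^{i\lambda\varphi(\gamma_pz)}w_p(z)\,d\mu(z),$$
where $w_p(z)=(\chi_p\psi)(\gamma_pz)\,(R|\gamma_p'(z)|)^\delta$. By Lemma 2.1(a), the functions $w_p$ are uniformly bounded and uniformly Lipschitz on $\Lambda$, and $w_p$ vanishes within a fixed distance of $y_p$.

For each level-$t$ cube $J$ meeting $\Lambda$, choose $z_J\in J\cap\Lambda$. Let $\nu_J$ be the image of $R^\delta\mu|_J$ under $z\mapsto\zeta=R(z-z_J)$. It has bounded mass and bounded support. Replacing $w_p$ by $w_p(z_J)$ on each $J$ changes $\mathcal J$ by $O(1/R)$. From now on we consider only pairs $(p,J)$ with $w_p(z_J)\ne0$.

*Step 2: linearization.* Put
$$\xi_{p,J}=\frac\lambda R\,D\gamma_p(z_J)^{\mathsf T}\nabla\varphi(x_p).$$
By (2.1),
$$|\xi_{p,J}|=\frac{R\,b_p}{|z_J-y_p|^2},\qquad\text{where }b_p\asymp1\text{ does not depend on }J.\tag{7.1}$$
The set $\gamma_pJ$ has diameter $O(R^{-2})$. Taylor's formula for $\varphi$ therefore gives
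$$\lambda\varphi(\gamma_p(z_J+\zeta/R))=\text{const}+\langle\xi_{p,J},\zeta\rangle+h_{p,J}(\zeta)+O(1/R),$$
where
$$h_{p,J}(\zeta)=\lambda\langle\nabla\varphi(\gamma_pz_J),\ \gamma_p(z_J+\zeta/R)-\gamma_pz_J\rangle-\langle\xi_{p,J},\zeta\rangle.$$
For bounded $\zeta$, the derivatives of $h_{p,J}$ of each order are $O(1)$. This follows from Lemma 2.1(a) and $|\nabla\varphi(\gamma_pz_J)-\nabla\varphi(x_p)|\lesssim1/R$.

Multiply $e^{ih_{p,J}}$ by a smooth cutoff and apply Fourier inversion. With $\hat\nu(\xi)=\int e^{i\langle\xi,\zeta\rangle}d\nu(\zeta)$, we obtain
$$|\mathcal J|\lesssim\frac1R+R^{-2\delta}\sum_{p,J}M_J(\xi_{p,J}),\qquad M_J(\xi)=\int\frac{|\hat\nu_J(\xi+\xi')|}{(1+|\xi'|)^{d+1}}\,d\xi'.\tag{7.2}$$

Let $\gamma$ be a $t$-chart at $z_J$. Then $\nu_J\lesssim g_*(\mu|_{\gamma^{-1}J})$, where $g$ is the map $R(\gamma-z_J)$ cut off near its pole. So Theorem B applies to $\nu_J$, uniformly in $J$.

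Let $\omega$ range over the unit lattice cubes in a ball $\{|\xi|\lesssim R\}$ that contains all the $\xi_{p,J}$. The function $M_J$ is constant up to a bounded factor on each $\omega$; write $M_J(\omega)$ for its supremum there. Theorem B, (3.2) and Jensen's inequality give
$$\sum_\omega M_J(\omega)^{2k}\lesssim R^{d-\sigma+\varepsilon}.\tag{7.3}$$

*Step 3: the frequencies are spread out.* Put $P_J(\omega)=R^{-\delta}\#\{p:\xi_{p,J}\in\omega\}$. Then $\sum_\omega P_J(\omega)\lesssim1$. We claim that
$$R^{-\delta}\sum_J\sum_\omega P_J(\omega)^2\lesssim R^{-\alpha}\log R.\tag{7.4}$$

Fix $p,p'$ and put $D=|y_p-y_{p'}|$. Suppose that $\xi_{p,J}$ and $\xi_{p',J}$ lie in the same unit cube. By (7.1), the function
$$f(z)=\log\frac{b_p|z-y_{p'}|^2}{b_{p'}|z-y_p|^2}$$
satisfies $f(z_J)=O(1/R)$. On a ball of fixed radius about $z_J$,
$$|\nabla f|\asymp|\iota(z-y_p)-\iota(z-y_{p'})|\asymp D.$$
If $RD$ is large, following the gradient flow shows that $z_J$ is within $O(1/(RD))$ of $\{f=0\}$. This zero set is a sphere of Apollonius, or a hyperplane, and it depends only on $p$ and $p'$.

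By (1.1) and (1.2), the number of such $J$ is $O(R^\delta(1+RD)^{-\alpha})$. When $RD$ is bounded, this bound is trivial. By Lemma 2.1(c) and $\alpha\le\delta$, for each $p$ we have
$$\sum_{p'}(1+R|y_p-y_{p'}|)^{-\alpha}\lesssim R^{\delta-\alpha}\log R.$$
So the number of triples $(p,p',J)$ in question is $O(R^{3\delta-\alpha}\log R)$. This proves (7.4).

*Step 4: conclusion.* By Hölder's inequality and then Cauchy–Schwarz,
$$\sum_\omega P_JM_J\lesssim\Big(\sum_\omega P_JM_J^k\Big)^{1/k}\le\Big(\sum_\omega P_J^2\Big)^{1/(2k)}\Big(\sum_\omega M_J^{2k}\Big)^{1/(2k)}.$$
Average over the $O(R^\delta)$ cubes $J$, and use (7.2)–(7.4) and concavity:
$$|\mathcal J|\lesssim R^{-1}+\big(R^{d-\sigma-\alpha+\varepsilon}\log R\big)^{1/(2k)}.$$
Since $R\asymp|\lambda|^{1/3}$, $\kappa_d(\alpha)\le1/6$, and $\varepsilon$ is arbitrary, Theorem A follows. ∎

## 8. The non-concentration exponent

Statements like part (a) below are well known; compare [K] and the references there. We include the short proof.

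**Proposition 8.1.**

(a) *If $\Gamma$ is Zariski dense, then (1.2) holds for some $\alpha>0$.*

(b) *If the conclusion of Theorem A holds with an exponent $\kappa\in(0,1)$, then $\kappa$ is a non-concentration exponent. The conclusion cannot hold with $\kappa>1$.*

*Proof.* (a) By Zariski density, $\Lambda$ lies in no sphere. The same is then true of each nonempty relatively open subset of $\Lambda$, as one sees by expanding it with a loxodromic element whose repelling point it contains.

By compactness and the use of charts, there is $c\in(0,1)$ with the following property. For every sphere $\Sigma$, every $x\in\Lambda$ and every $r\le1$, the set $\Lambda\cap B(x,r)$ contains a point $x'$ at distance at least $cr$ from $\Sigma$.

Let $x$ range over a maximal $4r$-separated subset of $\Lambda\cap\Sigma^{(r)}$. The balls $B(x',cr/2)$ are disjoint and lie in $\Sigma^{(3r)}\setminus\Sigma^{(cr/2)}$. By (1.1), their total measure is $\gtrsim\mu(\Sigma^{(r)})$. Hence
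$$\mu(\Sigma^{(3r)})\ge(1+c')\,\mu(\Sigma^{(cr/2)})$$
for a fixed $c'>0$. Iterating gives (1.2).

(b) First let $\Sigma$ be a hyperplane or a sphere whose radius is bounded below. Take $\varphi$ equal to the signed distance to $\Sigma$ near $\Sigma$, and let $\psi\ge0$ be a cutoff. Both can be chosen with uniformly bounded norms. The Fejér kernel gives
$$\mu(\Sigma^{(\varepsilon)})\lesssim\varepsilon\int_{|\lambda|\le1/\varepsilon}\Big|\int e^{i\lambda\varphi}\psi\,d\mu\Big|\,d\lambda\lesssim\varepsilon^\kappa.$$
In particular $\kappa\le\delta$, by (1.1).

Now let $\Sigma$ have small radius $r$. If $\varepsilon\gtrsim r$, use (1.1). Otherwise, apply the inverse of a chart at scale $r$, which maps $\Sigma$ to a sphere of radius $\gtrsim1$. This gives $\mu(\Sigma^{(\varepsilon)})\lesssim r^\delta(\varepsilon/r)^\kappa\le\varepsilon^\kappa$.

Finally, the amplitude $\psi=e^{-i\lambda\varphi}/\lambda$ has bounded $C^1$ norm for $\lambda\geq1$, and it rules out $\kappa>1$. ∎
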